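\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\En}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\imi}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Small eigenvalues of projective varieties]{Small eigenvalues of projective varieties:\\ A logarithmic Cheeger inequality}
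\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of magnitude of the small Laplace eigenvalues of an arbitrary complex projective variety with its Fubini--Study metric. Up to factors polynomial in the degree, the $k$-th eigenvalue equals $1/\log(2+1/h_k)$, where $h_k$ is the $k$-th Cheeger constant. This is a counterpart of the Schoen--Wolpert--Yau theorem on hyperbolic surfaces. It holds in every dimension and allows any singularities.

We also bound the eigenvalues from below by the inverse logarithm of the distance from the Chow form to the reducible polynomials. For the first eigenvalue, the coefficient of the logarithm has the optimal order in the degree.

We deduce the order of all small eigenvalues in projective families with reduced fibers over a base of any dimension. Logarithmic estimates were known for one-parameter degenerations, by work of Dai--Yoshikawa and Cao, with constants depending on the family.
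\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the \emph{small eigenvalues} of the Laplacian on complex projective varieties and their behavior under \emph{arbitrary degenerations}.

A variety will be a reduced algebraic subset $Z\subset\PP^N$ of pure dimension $n$, with $1\le n<N$. It may be singular or reducible. Its regular part carries the metric induced by the Fubini--Study form $\omega$, normalized so that lines have area one. It also carries the measure $\mu=\omega^n$, whose total mass is the degree $d$ of $Z$. The eigenvalues $0=\lambda_0\le\lambda_1\le\cdots$ of $Z$ are
\begin{equation}\label{eq:minmax}
\lambda_k(Z)=\inf_V\ \sup_{u\in V\setminus\{0\}}\frac{\En(u)}{\|u\|_2^2},\qquad \En(u)=\int_Z|\nabla u|^2\,d\mu,
\end{equation}
where $V$ runs over the $(k+1)$-dimensional subspaces of $C_c^\infty(Z_\reg)$. For singular $Z$, these are the eigenvalues of the Friedrichs extension, studied by Li and Tian~\cite{LT95}.

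Once the degree is fixed, only $\lambda_1,\dots,\lambda_{d-1}$ can come close to zero (see Remark~\ref{rem:lambda-d}). This leaves the following problem.

\begin{question}\label{q:main}
Let $Z$ range over all varieties of dimension $n$ and degree $d$. What is the order of magnitude of $\lambda_1(Z),\dots,\lambda_{d-1}(Z)$, and which geometric or algebraic quantities govern it?
\end{question}

For hyperbolic surfaces of fixed genus, the corresponding problem was solved by Schoen, Wolpert and Yau~\cite{SWY80}. Each small eigenvalue $\lambda_k$ is comparable to the least length of a system of geodesics that cuts the surface into $k+1$ pieces.

For projective varieties, the known answers concern a fixed degeneration $(Z_s)$ of smooth varieties over a disc. Gromov~\cite{Gro92} proved that $\lambda_1(Z_s)\ge c|s|^\alpha$. Dai and Yoshikawa~\cite{DY25} showed, for curves with reduced special fiber, that the small eigenvalues have order $1/\log(1/|s|)$. Cao~\cite{Cao26} extended this to all dimensions and all special fibers. In these theorems the constants depend on the family, and all small eigenvalues have the same order. A general sequence of varieties lies in no such family, and its eigenvalues can tend to zero at incomparable rates.

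\subsection{The logarithmic Cheeger inequality}
The $k$-th \emph{Cheeger constant} of $Z$ is
\[
h_k(Z)=\inf_{A_0,\dots,A_k}\ \max_{0\le a\le k}\frac{\vol_{2n-1}(\partial A_a)}{\vol_{2n}(A_a)},
\]
where $A_0,\dots,A_k\Subset Z_\reg$ are disjoint non-empty open sets with smooth boundary. Our main result answers Question~\ref{q:main} in terms of these constants.

\begin{thm}\label{thm:main}
There is a constant $C$, depending only on $N$, such that for every variety $Z\subset\PP^N$ of degree $d$ and every $1\le k<d$,
\[
\frac{d^{-C}}{\log\bigl(2+1/h_k(Z)\bigr)}\ \le\ \lambda_k(Z)\ \le\ \frac{d^{C}}{\log\bigl(2+1/h_k(Z)\bigr)}.
\]
\end{thm}

For small $h_1$, the lower bound is exponentially stronger than Cheeger's inequality $\lambda_1\ge h_1^2/4$ \cite{Che70}. Since $Z$ spans a linear space of dimension less than $(n+1)d$, the factors $d^{\pm C}$ can also be replaced by constants depending only on $n$ and $d$.

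\subsection{Distance to reducible polynomials}
The proof passes through an algebraic quantity. For a non-zero form $f$, let $\|f\|$ be its maximum modulus on the unit sphere, and set
\[
\delta_k(f)=\inf\frac{\|f-f_0f_1\cdots f_k\|}{\|f\|}\in[0,1].
\]
The infimum is over forms $f_0,\dots,f_k$ of positive degrees adding up to $\deg f$.

\begin{thm}\label{thm:distance}
Let $1\le k<d$. There is a constant $C$, depending only on $N$, with the following properties.
\begin{enumerate}
\item If $Z\subset\PP^N$ is defined by a squarefree form $f$ of degree $d$, then
\[
\frac1{\lambda_k(Z)}\le Ck^5d^2\Bigl(d\log d+\log\frac1{\delta_k(f)}\Bigr)\qquad\text{and}\qquad h_k(Z)\ge d^{-Cd}\,\delta_k(f).
\]
\item The first inequality holds for every variety $Z\subset\PP^N$ of degree $d$, with $f$ replaced by the Chow form $F_Z$.
\end{enumerate}
\end{thm}

For $k=1$, the factor $d^2$ in front of $\log(1/\delta_1)$ is optimal in every dimension (Section~\ref{ss:optimal}). Reducible forms define singular hypersurfaces, so $\delta_k(f)$ is at least the relative distance from $f$ to the discriminant.

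There is no converse to Theorem~\ref{thm:distance} near non-reduced cycles. The conics $w^2=tz_0z_1$ have $\delta_1\to0$ as $t\to0$. Their first eigenvalues stay bounded below, because their area forms stay bounded in the parametrization $[a^2:b^2:\sqrt t\,ab]$. The next result shows that non-reduced limits are the only obstruction.

\subsection{Families with several parameters}
Let $S$ be an analytic subset of an open set in some $\C^l$. Let $(Z_s)_{s\in S}$ be a family of effective cycles of dimension $n$ and degree $d$, given by a holomorphic map to the Chow variety of $\PP^N$. Denote by $S_k$ the set of $s$ for which $Z_s$ has more than $k$ components, counted with multiplicity, and put
\[
L_k(s)=\log\Bigl(2+\frac1{\dist(s,S_k)}\Bigr).
\]

\begin{thm}\label{thm:families}
Let $K\subset S$ be compact and let $1\le k<d$.
\begin{enumerate}
\item There is $c_K>0$ such that $\lambda_k(Z_s)\ge c_K/L_k(s)$ whenever $s\in K$ and $Z_s$ is reduced.
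\item If $Z_s$ is reduced for all $s\in K$, there is $C_K$ such that $\lambda_k(Z_s)\le C_K/L_k(s)$ on $K$.
\end{enumerate}
\end{thm}

These estimates are unaffected by a uniformly equivalent change of metric. When $S$ is a disc, they give the two-sided estimate of~\cite{DY25} and, for projective families, the lower bound of~\cite{Cao26}.

\subsection{Applications and outlook}
Near a nodal curve, the answer can be read off the dual graph.

\begin{cor}\label{cor:nodal}
Let $(Z_s)_{s\in S}$ be a flat family of curves in $\PP^N$ such that $Z_0$ is connected and nodal, with dual graph $G=(V,E)$. Let $xy=t_e(s)$ be a local equation of the family at the node $e$. For $s$ near $0$ with $Z_s$ smooth, give $e$ the length $\ell_e=\log(1/|t_e(s)|)$. Then, for $1\le k<|V|$ and uniformly in $s$, the number $1/\lambda_k(Z_s)$ is comparable to the length of the $k$-th longest edge in a minimal spanning tree of $G$.
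\end{cor}

This can be restated with the layered graphs of Amini and Nicolussi~\cite{AN25}. Along a subsequence of any sequence of smooth fibers tending to $Z_0$, the edges fall into layers $\pi_1,\dots,\pi_r$. Lengths within a layer are comparable, and they are negligible compared with those in the preceding layer. The $j$-th graded minor is obtained by deleting the earlier layers and contracting the later ones. A minimal spanning tree eventually meets $\pi_j$ in a maximal forest of this minor. The size of that forest is therefore the number of eigenvalues of order $1/\ell_e$, $e\in\pi_j$.

A second application is arithmetic.

\begin{cor}\label{cor:height}
Let $f$ be an absolutely irreducible form of degree $d\ge2$ with integer coefficients of absolute value at most $H\ge2$. Then the hypersurface $\{f=0\}\subset\PP^N$ has $\lambda_1\ge c(N,d)/\log H$.
\end{cor}

Our arguments use linear projections, so they do not cover the non-projective K\"ahler families allowed in~\cite{Cao26}. We have not tried to optimize the exponent in Theorem~\ref{thm:main} or the power of $k$ in Theorem~\ref{thm:distance}.

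\subsection{Notes and references to related work}
Gromov~\cite{Gro92} bounded the number of small eigenvalues of a semi-algebraic set in terms of its degree. Li and Tian~\cite{LT95} proved heat kernel bounds that are uniform over projective varieties. Continuity of the spectrum in one-parameter degenerations is due to Ji--Wentworth~\cite{JW92} and Yoshikawa~\cite{Yos97}. For hyperbolic surfaces, Burger~\cite{Bur90} refined~\cite{SWY80} to an asymptotic comparison with a weighted graph.

The closest works are~\cite{DY25} and~\cite{Cao26}. The first uses analytic torsion. It observes that, along the degenerations of curves considered there, the small eigenvalues are comparable to the inverse logarithm of the length of a vanishing cycle. Theorem~\ref{thm:main} is a uniform version of this observation in all dimensions. The second uses semistable reduction, a uniform Skoda inequality and auxiliary Monge--Amp\`ere equations. We use neither approach.

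Several of our tools are borrowed. We view a function on a branched covering as a multiple-valued function in the sense of Almgren, and Lemma~\ref{lem:poincare} is a version of his Poincar\'e inequality, see~\cite{DS11}. Detecting factors of a polynomial by monodromy and symmetric functions of roots is the principle behind the trace tests of numerical algebraic geometry~\cite{SVW02}. The distance to the reducible polynomials was studied by Kaltofen and May~\cite{KM03}. Lemma~\ref{lem:cutoff} is an instance of the Chern--Levine--Nirenberg inequality. Lemma~\ref{lem:separate} uses the singular weights of Bombieri~\cite{Bom70}. It is an effective substitute for the passage to reduced limits by base change and normalization, as in~\cite{Yos97,AK10}.

\subsection{Organization of the paper}
Section~\ref{sec:prel} collects facts on polynomials, projections and random pencils. In Section~\ref{sec:split}, we show that a small eigenvalue or a small Cheeger constant makes the sheets of a projection separate along many lines, outside a few tiny discs. Section~\ref{sec:factor} turns this separation into an approximate factorization and proves Theorem~\ref{thm:distance}. Section~\ref{sec:test} goes back from factorizations to test functions and proves Theorem~\ref{thm:families} and the corollaries. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

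\subsection{Basic notation}
We assume $d\ge2$ throughout. The letters $c$ and $C$ denote positive constants that depend only on $N$ and may change from line to line. We use the conventions $1/0=\infty$, $1/\infty=0$ and $\dist(s,\varnothing)=\infty$, and we write $\imi=\sqrt{-1}$.

The modulus of a form at a point of projective space is computed at a unit vector representing the point. For a polynomial $H$, the largest modulus of a coefficient is denoted by $|H|_\infty$.

\section{Preliminaries}\label{sec:prel}

This section fixes the objects used in the proofs: linear projections, the monic equations attached to them, and random pencils.

\subsection{Polynomials}
We use the Remez inequality of Brudnyi and Ganzburg~\cite{BG73}. If $K\subset\R^l$ is a convex body, $K'\subset K$ has positive measure, and $H$ is a polynomial of degree at most $\nu$, then
\begin{equation}\label{eq:remez}
\sup_K|H|\le\bigl(4l\vol(K)/\vol(K')\bigr)^\nu\sup_{K'}|H|.
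\end{equation}
Complex coefficients are allowed, as one sees by taking real parts of multiples of $H$.

Let $D$ be a non-zero form of degree $\nu\ge1$ on $\C^{n+1}$. Applying~\eqref{eq:remez} to cones in the unit ball gives
\begin{equation}\label{eq:sublevel}
\omega^n\bigl(\{y\in\PP^n:|D(y)|\le s\|D\|\}\bigr)\le Cs^{1/\nu}.
\end{equation}
Cauchy's estimate on balls of radius $1/\nu$ gives
\begin{equation}\label{eq:cauchy}
|\nabla D(z)|\le C\nu\|D\|\qquad\text{for }|z|\le1+1/\nu.
\end{equation}

\subsection{Projections and equations}
Let $Q\subset\PP^N$ be a linear subspace of dimension $N-n-1$ disjoint from $Z$. Let $\xi\colon\C^{N+1}\to\C^{n+1}$ be the orthogonal projection whose kernel is the cone over $Q$. It induces a finite map $p\colon Z\to\PP^n$ of degree $d$. On the cone over $Z$ we have
\begin{equation}\label{eq:xi}
|\xi(x)|\ge\dist(Q,Z)\,|x|.
\end{equation}

A \emph{branch hypersurface} is a set $B=\{b=0\}\subset\PP^n$, with $b$ a form of degree $d(d-1)$ and $\|b\|=1$, such that $p$ is an unramified covering over $\PP^n\setminus B$. One always exists: choose a linear form that separates the points of a general fiber, and take the discriminant of its characteristic polynomial.

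\begin{defi}
Let $W$ be a holomorphic section of $p^*\mathcal O(m)$ on $Z\setminus p^{-1}(B)$, with $m\ge1$ and $|W|\le1$ in the pulled back metric. The associated \emph{equation of weight $m$} is
\[
P(z,w)=\prod_{\xi(x)=z}\bigl(w-W(x)\bigr)=w^d+a_1(z)w^{d-1}+\dots+a_d(z),
\]
where $x$ runs over the cone over $Z$.
\end{defi}

By Riemann's extension theorem, $a_j$ is a form of degree $jm$. Thus $P$ is homogeneous when $w$ is given weight $m$. A \emph{$(k,\eps)$-factorization} of $P$ is a collection $P_0,\dots,P_k$ of polynomials, homogeneous in the same sense and monic in $w$, of positive degrees in $w$ adding up to $d$, such that
\[
|P-P_0\cdots P_k|_\infty\le\eps.
\]

\begin{lem}\label{lem:tube}
Let $Y\subset\PP^M$, with $M\le N$, be an algebraic set of pure dimension $l<M$ and degree $\nu$. A random linear subspace of dimension $M-l-1$ comes within distance $r\le1$ of $Y$ with probability at most $C\nu r^2$.
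\end{lem}

\begin{proof}
By Lelong's inequality, a ball of radius $r/2$ centered on $Y$ contains volume at least $cr^{2l}$ of $Y$. So $Y$ is covered by $C\nu r^{-2l}$ balls of radius $r$. A random subspace of codimension $l+1$ comes within distance $2r$ of a given point with probability at most $Cr^{2l+2}$.
\end{proof}

Lelong's inequality also gives the crude bound
\begin{equation}\label{eq:crude}
\lambda_k(Z)\le d^C\qquad\text{for }k<d.
\end{equation}
Indeed, an irreducible component of $Z$ is connected and meets every hyperplane, so it contains $d$ points at mutual distances at least $c/d$. Bump functions around these points prove~\eqref{eq:crude}.

\subsection{Random pencils}
A \emph{flag} is a triple $Q\subset\Lambda\subset\Pi$ of linear subspaces of $\PP^N$, of dimensions $N-n-1$, $N-n$ and $N-n+1$. Given $Q$, the spaces $\Lambda$ and $\Pi$ correspond to a point $y\in\PP^n$ and a line $L$ through $y$. We write the flag as $(Q,y,L)$, so that $p^{-1}(y)=Z\cap\Lambda$ and $p^{-1}(L)=Z\cap\Pi$.

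Random flags follow the unitarily invariant law, and $\E$ denotes expectation. The line $L$ is a round sphere of area one and diameter $\sqrt\pi/2<1$. Given $(Q,L)$, the point $y$ is uniform on it.

Almost surely, $Q$ misses $Z$, the curve $Z_\reg\cap\Pi$ is smooth, and $p$ has $d$ holomorphic local inverses near $y$. For a function $u$ on $Z$ and a point $x\in p^{-1}(y)$, compose $u$ with the local inverse through $x$ and restrict to $L$. We denote by $\nabla_Lu(x)$ the gradient of this function at $y$.

\begin{lem}\label{lem:crofton}
Let $\phi\ge0$ be a Borel function on $Z$ and let $u$ be locally Lipschitz on $Z_\reg$. With sums over $x\in p^{-1}(y)$, we have
\begin{gather}
\E\sum_x\phi(x)=\int\phi\,d\mu,\qquad \E\sum_x\phi(x)|\nabla_Lu(x)|^2=\frac1n\int\phi\,|\nabla u|^2d\mu,\label{eq:crofton}\\
\E\sum_x|\nabla_Lu(x)|\le\int|\nabla u|\,d\mu.\label{eq:crofton1}
\end{gather}
\end{lem}

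\begin{proof}
By Crofton's formula, the averages of the currents of integration on $\Lambda$ and $\Pi$ are $\omega^n$ and $\omega^{n-1}$. This gives the first identity. For the second, average first over $y\in L$. By conformal invariance, the result is $\int_{Z\cap\Pi}2\imi\,\phi\,\partial u\wedge\bar\partial u$. Now use $|\nabla u|^2\omega^n=2n\imi\,\partial u\wedge\bar\partial u\wedge\omega^{n-1}$.

For~\eqref{eq:crofton1}, write $2|\nabla_Lu|\le\phi+\phi^{-1}|\nabla_Lu|^2$ with $\phi=|\nabla u|+\tau$, apply~\eqref{eq:crofton}, and let $\tau\to0$.
\end{proof}

\subsection{Logarithmic cut-off}
Fix a projection $p$ and a form $D$ of degree $\nu$ on $\C^{n+1}$ with $\|D\|=1$. For $T>0$, set
\[
\chi_T=\min\bigl\{1,\max\{0,\,3+4T^{-1}\log|D|\}\bigr\}\circ p.
\]
This Lipschitz function vanishes where $|D|\le e^{-3T/4}$ and equals one where $|D|\ge e^{-T/2}$.

\begin{lem}\label{lem:cutoff}
We have $\En(\chi_T)\le Cd\nu/T$.
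\end{lem}

\begin{proof}
Let $\psi=\max\{\log|D|,-T\}\circ p$. On the normalization of a general curve section $Z\cap\Pi$, the measure $\frac\imi\pi\partial\bar\partial\psi+\nu p^*\omega$ is positive and has mass $d\nu$. Since $0\le-\psi\le T$, integration by parts gives $\int2\imi\,\partial\psi\wedge\bar\partial\psi\le2\pi Td\nu$ on this curve. Averaging over $\Pi$ yields $\En(\psi)\le2\pi nTd\nu$. Finally, $|\nabla\chi_T|\le4|\nabla\psi|/T$.
\end{proof}

It follows that we may use in~\eqref{eq:minmax} any bounded function of finite energy that is locally Lipschitz on a dense Zariski open subset of $Z_\reg$. To see this, choose $D$ vanishing on the image of the complement, multiply by $\chi_T$, let $T\to\infty$, and smooth.

\section{Splittings along pencils}\label{sec:split}

In this section we show that if $\lambda_k$ or $h_k$ is small, then the sheets of a suitable projection fall into $k+1$ groups that communicate only above tiny discs.

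\subsection{Splittings}
We say that a partition of the fiber $p^{-1}(y)$ \emph{persists along $L$ at scale $\rho$} if the following holds. There are finitely many disjoint closed round discs in $L\setminus\{y\}$, with radii of sum less than $\rho$ and with complement $\Omega\subset L$, such that the partition is induced by a locally constant function on $p^{-1}(\Omega)$.

Persistence is an open condition on flags whose fiber has $d$ points. Indeed, after enlarging the discs slightly, the function is locally constant on the compact set $p^{-1}(\overline\Omega)$, and so it extends to a neighborhood of this set in $Z$. In particular, the events considered below are measurable.

We fix $r=c_0/d$. The constant $c_0\le1$ is chosen so that the probability in Lemma~\ref{lem:tube} is at most $1/5$ whenever $\nu\le d^2$.

\begin{defi}
A \emph{$(k,\rho)$-splitting} of $Z$, with $0<\rho\le1/10$, consists of
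\begin{itemize}
\item a center $Q$ with $\dist(Q,Z)\ge r$, and a branch hypersurface $B$;
\item a point $y\in\PP^n$ with $\dist(y,B)\ge r$;
\item a partition of $p^{-1}(y)$ into non-empty sets $I_0,\dots,I_k$ that persists at scale $\rho$ along at least half of the lines through $y$.
\end{itemize}
\end{defi}

\begin{thm}\label{thm:split}
Let $1\le k<d$. For suitable constants $c$ and $C$, the variety $Z$ has a $(k,\rho)$-splitting in each of the following cases, provided that $\rho\le1/10$:
\begin{enumerate}
\item $\rho=Cd\exp\bigl(-c/(k^5d^2\lambda)\bigr)$ for some $\lambda>\lambda_k(Z)$;
\item $\rho=30nd^2h$ for some $h>h_k(Z)$.
\end{enumerate}
\end{thm}

We prepare the proof with two lemmas.

\subsection{A Poincar\'e inequality for fibers}
For unordered $d$-tuples $\alpha,\beta$ of points in a Euclidean space, let
\[
\G(\alpha,\beta)=\min_\sigma\Bigl(\sum_i|\alpha_i-\beta_{\sigma(i)}|^2\Bigr)^{1/2},
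\]
the minimum being over permutations. This is a metric. For tuples of real numbers, the minimum is attained by matching them in increasing order. Given a map $U$ on $Z$, let $U(\Lambda)$ be the tuple of its values on $Z\cap\Lambda$.

\begin{lem}\label{lem:poincare}
Let $\Lambda,\Lambda'$ be independent random subspaces of dimension $N-n$. Let $u,u_0,\dots,u_k\in C_c^\infty(Z_\reg)$ and $U=(u_0,\dots,u_k)$. Then
\[
\E\,\G\bigl(U(\Lambda),U(\Lambda')\bigr)^2\le n\sum_{a=0}^k\En(u_a),\qquad \E\,\G\bigl(u(\Lambda),u(\Lambda')\bigr)\le n\int|\nabla u|\,d\mu.
\]
\end{lem}

\begin{proof}
Write $\Lambda$ and $\Lambda'$ as intersections of $n$ independent random hyperplanes each, and pass from one to the other by replacing one hyperplane at a time. Two consecutive subspaces almost surely meet in a center $Q$ and span a space $\Pi$. They thus correspond to two points of a line $L$. Let $(y_s)_{0\le s\le1}$ be the shortest geodesic joining these points, at constant speed.

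Given $(Q,L)$, the law of this segment is invariant under rotations of $L$. So it almost surely avoids the finitely many branch points on $L$. Matching the two fibers by path lifting shows that their images under $U$ are at distance at most
\[
\int_0^1\Bigl(\sum_{x\in p^{-1}(y_s)}\sum_a|\nabla_Lu_a(x)|^2\Bigr)^{1/2}ds.
\]
For each $s$, the law of $(Q,y_s,L)$ is unitarily invariant, so Lemma~\ref{lem:crofton} applies to it. The mean square of the distance is therefore at most $\frac1n\sum_a\En(u_a)$. For a single function $u$, its mean is at most $\int|\nabla u|\,d\mu$. The triangle inequality over the $n$ steps completes the proof.
\end{proof}

\subsection{A criterion}

\begin{lem}\label{lem:criterion}
Let $0<\rho\le1/10$. Let each of $v_1,\dots,v_k$ be the sum of a constant and an element of $C_c^\infty(Z_\reg)$. Assume that each of the following events has probability at least $9/10$.
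\begin{enumerate}
\item[(i)] No $v_j$ takes a value in $[1/3,2/3]$ on $p^{-1}(y)$, and the map $x\mapsto\{j:v_j(x)>1/2\}$ takes at least $k+1$ values on $p^{-1}(y)$.
\item[(ii)] The pair $(Q,L)$ satisfies
\[
\int_L\ \sum_{x\in p^{-1}(y')}\ \sum_{j\,:\,1/3<v_j(x)<2/3}|\nabla_Lv_j(x)|\;\omega(y')\le\rho/3.
\]
\end{enumerate}
Then $Z$ has a $(k,\rho)$-splitting.
\end{lem}

\begin{proof}
Take a general pair $(Q,L)$ satisfying (ii). By Sard's theorem and the coarea formula, there is $t\in(1/3,2/3)$ such that the sets $p^{-1}(L)\cap\{v_j=t\}$ are finite unions of closed curves whose projections to $L$ have total length less than $2\rho$.

A closed curve of length $l$ lies in a closed disc of radius $l/2$. Two intersecting discs lie in a disc whose radius is the sum of theirs. The projected curves are therefore covered by disjoint closed discs with radii of sum less than $\rho$. These discs have total area at most $\pi\rho^2$. Above their complement, the map $x\mapsto\{j:v_j(x)>t\}$ is locally constant.

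Call a flag good if (i) holds and the partition defined by the map in (i) persists along $L$ at scale $\rho$. This partition depends only on $(Q,y)$. We have shown that good flags have probability at least $1-1/10-1/10-\pi/100>3/4$. So with probability at least $1/2$, the pair $(Q,y)$ forms a good flag with at least half of the lines through $y$. Hence, with probability at least $1/3$ in $Q$, such points $y$ fill at least a quarter of $\PP^n$.

By the choice of $r$, we can pick such a center $Q$ with $\dist(Q,Z)\ge r$, then a branch hypersurface $B$, and then such a point $y$ with $\dist(y,B)\ge r$. It remains to merge classes of the partition until exactly $k+1$ are left.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:split}(1)}
Put $\eta=20nk^5d^2\lambda$. Taking $C\ge1$ and $c$ small, we may assume that $\eta\le1/90$. Let $V\subset C_c^\infty(Z_\reg)$ be a space of dimension $k+1$ on which $\En(u)\le\lambda\|u\|_2^2$, with orthonormal basis $u_0,\dots,u_k$.

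\smallskip
\emph{Step 1: a function with $k+1$ separated values.}
Let $\sigma^2=n(k+1)\lambda$, so that $\sigma\le1/2$. By Lemma~\ref{lem:poincare}, we can fix a general $\Lambda_0$ such that $\E\,\G(U(\Lambda),U(\Lambda_0))^2\le\sigma^2$. It follows that
\begin{equation}\label{eq:concentration}
\E\,\G\bigl(u(\Lambda),u(\Lambda_0)\bigr)^2\le\sigma^2\|u\|_2^2\qquad\text{for all }u\in V.
\end{equation}
The Euclidean norm of a tuple is $1$-Lipschitz for $\G$, and $\E|u(\Lambda)|^2=\|u\|_2^2$ by~\eqref{eq:crofton}. Hence
\begin{equation}\label{eq:restriction}
|u(\Lambda_0)|\ge(1-\sigma)\|u\|_2.
\end{equation}
In particular, restriction to $Z\cap\Lambda_0$ is injective on $V$.

Choose $x_0,\dots,x_k\in Z\cap\Lambda_0$ maximizing $|\det(u_a(x_j))|$, and let $u\in V$ be the function with $u(x_j)=j$ for all $j$. By Cramer's rule, $|u|\le0+1+\dots+k\le k^2$ on $Z\cap\Lambda_0$. So $\|u\|_2^2\le4dk^4$ by~\eqref{eq:restriction}.

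\smallskip
\emph{Step 2: choice of gaps.}
Let $a_1\le\dots\le a_d$ be the values of $u$ on $Z\cap\Lambda_0$, and let $u_{(1)}\le\dots\le u_{(d)}$ be its values on the random fiber. For $1\le i<d$, set $g_i=a_{i+1}-a_i$ and
\[
e_i=\int_{\{a_i<u<a_{i+1}\}}|\nabla u|^2d\mu+\E\,(u_{(i)}-a_i)^2+\E\,(u_{(i+1)}-a_{i+1})^2.
\]
By~\eqref{eq:concentration}, we have $\sum_ie_i\le(\lambda+2\sigma^2)\|u\|_2^2\le\eta/d$.

For $1\le j\le k$, the interval $[j-1,j]$ is the union of at most $d$ non-degenerate gaps $[a_i,a_{i+1}]$. The sum of $g_i^2$ over these gaps is at least $1/d$. So for one of them, with index $i_j$, the ratio $e_{i_j}/g_{i_j}^2$ is at most $d$ times the sum of their $e_i$. This gives indices $1\le i_1<\dots<i_k<d$ with
\begin{equation}\label{eq:gaps}
\sum_{j=1}^ke_{i_j}/g_{i_j}^2\le\eta.
\end{equation}
We will apply Lemma~\ref{lem:criterion} to the functions $v_j=(u-a_{i_j})/g_{i_j}$.

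\smallskip
\emph{Step 3: the exponential gain.}
Let $\kappa(t)=\min\{1,\max\{0,t\}\}$. Define functions of the flag by
\[
\Phi=\max_j\max\Bigl\{\kappa\Bigl(\frac{u_{(i_j)}-a_{i_j}}{g_{i_j}}\Bigr),\ \kappa\Bigl(\frac{a_{i_j+1}-u_{(i_j+1)}}{g_{i_j}}\Bigr)\Bigr\},\qquad
J^2=\sum_x\ \sum_{j\,:\,0<v_j(x)<1}|\nabla_Lv_j(x)|^2.
\]
By~\eqref{eq:gaps} and~\eqref{eq:crofton}, we have $\E(\Phi^2+J^2)\le\eta$.

If $\Phi<1/3$, then $v_j<1/3$ at the $i_j$ lowest points of the fiber, and $v_j>2/3$ at the others. Thus (i) fails with probability at most $9\eta\le1/10$.

With probability at least $9/10$, the pair $(Q,L)$ satisfies $\int_L(\Phi^2+J^2)\,\omega\le10\eta$. Fix such a pair. On $L$, the function $\Phi$ is bounded. Outside a finite set, it is locally obtained by taking maxima and minima of the branches of $\kappa(v_j)$ and $1-\kappa(v_j)$. So $\Phi\in W^{1,2}(L)$ and $|\nabla\Phi|\le J$ almost everywhere.

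Trudinger's inequality~\cite{Tru67} on the sphere states that $\int_L\exp(c\Phi^2/\|\Phi\|_{W^{1,2}}^2)\,\omega\le C$. It shows that $\{\Phi\ge1/3\}$ has area at most $Ce^{-c/\eta}$. The integrand in (ii) vanishes outside this set and is at most $dJ$ on it. By the Cauchy--Schwarz inequality, the integral in (ii) is at most $Cde^{-c/\eta}$, with new constants. Lemma~\ref{lem:criterion} now applies. \qed

\begin{remark}\label{rem:lambda-d}
The derivation of~\eqref{eq:restriction} is valid for every $k$. For $k=d$, restriction to $d$ points cannot be injective, so $\sigma\ge1$. Hence $\lambda_d(Z)\ge1/(n(d+1))$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:split}(2)}
Choose $A_0,\dots,A_k$ with isoperimetric ratios less than $h$. For every $\tau>0$, cutting off in a thin collar of the boundary gives functions $v_a\in C_c^\infty(A_a)$ with
\[
0\le v_a\le1,\qquad\int|\nabla v_a|\,d\mu\le h\,\mu(A_a),\qquad\mu\bigl(A_a\cap\{v_a\ne1\}\bigr)\le\tau.
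\]
Let $q_a$ be the probability that $\Lambda$ meets $A_a$. By~\eqref{eq:crofton}, we have $0<\mu(A_a)\le dq_a$.

The maximum of $v_a$ on the fiber equals $1$ with probability at least $q_a-\tau$, and equals $0$ with probability at least $1-q_a$. Since the maximum is $1$-Lipschitz for $\G$, Lemma~\ref{lem:poincare} gives $2(q_a-\tau)(1-q_a)\le nhdq_a$. Letting $\tau\to0$, we get $1-q_a\le ndh/2$.

Now fix $\tau\le ndh/2$. With probability at least $1-nd^2h\ge9/10$, the fiber meets every $A_a$ and avoids every $A_a\cap\{v_a\ne1\}$. So $v_1,\dots,v_k$ satisfy hypothesis (i) of Lemma~\ref{lem:criterion}. By~\eqref{eq:crofton1}, the integral in (ii) has mean at most $dh$. It is therefore at most $10dh\le\rho/3$ with probability at least $9/10$. \qed

\section{Approximate factorization}\label{sec:factor}

The goal of this section is the following proposition, from which we then derive Theorem~\ref{thm:distance}.

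\begin{prop}\label{prop:factor}
Suppose that $Z$ has a $(k,\rho)$-splitting with center $Q$ and branch hypersurface $B$. Then every equation $P$ of weight $m$ for $(Q,B)$ has a $(k,\,d^{Cmd}\rho)$-factorization.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:factor}}
Choose unitary coordinates with $y=[1:0:\dots:0]$, and write $z=(1,\zeta)$ with $\zeta\in\C^n$. The ball $|\zeta|<r$ misses $B$. On it, $W$ has holomorphic branches $w_x(\zeta)$, indexed by $x\in p^{-1}(y)$, with $|w_x|\le2^{m/2}$. Set $d_a=|I_a|$ and
\[
G_a(\zeta,w)=\prod_{x\in I_a}\bigl(w-w_x(\zeta)\bigr)=\sum_{j=0}^{d_a}g_{a,j}(\zeta)\,w^{d_a-j}.
\]
Then $P=G_0\cdots G_k$. We define $P_a$ by replacing each $g_{a,j}$ with its Taylor polynomial of degree $jm$ at the origin, and homogenizing.

\smallskip
\emph{Step 1: estimate on a line.}
Let $\theta\in\C^n$ be a unit vector such that the partition persists along the line $\zeta=t\theta$, and let $\Omega$ be the corresponding complement of discs. We claim that
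\begin{equation}\label{eq:line}
|G_a-P_a|(t\theta,w)\le C^{md}r^{-2}\rho\qquad\text{for }|t|\le r/4,\ |w|\le1.
\end{equation}

The sets $\Omega$ and $\Omega\cap\{|t|<r\}$ are connected. For the second one, join a point to the origin along a radius, and bypass each disc along an arc of a slightly larger circle inside $\{|t|<r\}$. This is possible because a circle meets a round disc in a connected set.

Fix $j$, and write $s=jm$ and $g(t)=g_{a,j}(t\theta)$. Over $\Omega\setminus B$, persistence singles out $d_a$ points in each fiber. Up to sign, the $j$-th elementary symmetric function of the values of $W$ at these points is a holomorphic function $\tilde g$ that agrees with $g$ near the origin. It satisfies
\[
|\tilde g(t)|\le2^d(1+|t|^2)^{s/2}.
\]
So $\tilde g$ extends to $\Omega\cap\C$, and $\tilde g=g$ on $\Omega\cap\{|t|<r\}$. After enlarging the discs slightly, we may assume that $\infty\notin\partial\Omega$ and that $\tilde g$ is holomorphic near $\partial\Omega$. Put
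\[
F(t)=\frac1{2\pi\imi}\int_{\partial\Omega}\Bigl(\frac{1+t\bar\tau}{1+|\tau|^2}\Bigr)^{s+1}\frac{\tilde g(\tau)\,d\tau}{\tau-t},\qquad R=\one_\Omega\,\tilde g-F.
\]

Then $R$ is a polynomial of degree at most $s$. To see this, let $F_0$ be the same integral without the factor in parentheses. That factor is a polynomial in $t$ of degree at most $s+1$, equal to one at $t=\tau$. So $F-F_0$ is a polynomial of degree at most $s$. By Cauchy's formula, $\one_\Omega\tilde g-F_0$ extends to an entire function, and it is $O(|t|^s)$ at infinity.

For $|t|\le1$, we have $|1+t\bar\tau|^2\le2(1+|\tau|^2)$. Moreover, the area integral of $|\tau-t|^{-1}$ over $|t|<1$ is at most $C(1+|\tau|^2)^{-1/2}$. Therefore
\[
\int_{|t|<1}|F|\le C^{md}\int_{\partial\Omega}\frac{|d\tau|}{1+|\tau|^2}\le C^{md}\rho.
\]
On $\{|t|<r\}$ we have $g-R=F+(1-\one_\Omega)g$. The last term is bounded by $C^{md}$ and supported on a set of area at most $C\rho^2$. So the holomorphic function $g-R$ has $L^1$-norm at most $C^{md}\rho$ on this disc. It is thus bounded by $C^{md}r^{-2}\rho$ for $|t|\le r/2$.

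The Taylor series of $g$ and $g-R$ have the same terms of degree greater than $s$. By Cauchy's estimates, the sum of these terms has modulus at most $C^{md}r^{-2}\rho$ for $|t|\le r/4$. Summing over $j$ gives~\eqref{eq:line}.

\smallskip
\emph{Step 2: from lines to coefficients.}
Cauchy's estimates also give $|G_a|,|P_a|\le C^{md_a}$ for $|\zeta|\le r/4$ and $|w|\le1$. Hence $H=P-P_0\cdots P_k$ is bounded by $C^{md}r^{-2}\rho$ at the points in~\eqref{eq:line}.

The points $t\theta$ in question fill at least half of the ball $|\zeta|\le r/4$, so they form a set of volume at least $cr^{2n}$. For each $w$ with $|w|\le1$, apply~\eqref{eq:remez} to this set inside the unit polydisc. As $H$ has degree at most $md$ in $\zeta$, we obtain
\[
|H|\le(Cr^{-2n})^{md}\,r^{-2}\rho\le d^{Cmd}\rho
\]
on the unit polydisc in $(\zeta,w)$. The coefficients of $H$ satisfy the same bound. \qed

\subsection{Proof of Theorem~\ref{thm:distance}}
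(1) Suppose that $Z=\{f=0\}$ has a $(k,\rho)$-splitting. Choose unitary coordinates $(z,w)$ in which $Q$ is the point $q=(0,1)$. By~\eqref{eq:xi}, the section $W=rw$ satisfies $|W|\le1$. Its equation $P$ has weight one, and
\[
f(z,w)=f(q)\,r^{-d}P(z,rw).
\]
Since $|f(q)|\le\|f\|$, Proposition~\ref{prop:factor} gives $\delta_k(f)\le d^{Cd}\rho$. This inequality is trivial for $\rho>1/10$. It therefore holds for both values of $\rho$ in Theorem~\ref{thm:split}. Letting $\lambda\to\lambda_k$ and $h\to h_k$, we get
\[
\delta_k(f)\le d^{Cd}\exp\bigl(-c/(k^5d^2\lambda_k)\bigr)\qquad\text{and}\qquad\delta_k(f)\le d^{Cd}h_k.
\]
These are the two claimed inequalities.

\smallskip
(2) Let $\PP^M$ be the projective space of linear maps $\xi\colon\C^{N+1}\to\C^{n+1}$, with Fubini--Study form $\omega_M$. Consider the incidence variety
\[
I=\{(x,\xi)\in\PP^N\times\PP^M:\xi(x)=0\}.
\]
The projection $\varpi\colon I\to\PP^N$ is a homogeneous bundle with fiber $\PP^{M-n-1}$. The Chow form $F_Z$ is a squarefree form of degree $(n+1)d$, and $\varpi^{-1}(Z)$ maps birationally onto the hypersurface $Y=\{F_Z=0\}\subset\PP^M$, see~\cite[Chapter~3]{GKZ94}.

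By unitary invariance, the fiber integrals $\varpi_*\omega_M^{M-1}$ and $\varpi_*\omega_M^{M-2}$ are positive constant multiples of $\omega^n$ and $\omega^{n-1}$. For $u\in C_c^\infty(Z_\reg)$, view $u\circ\varpi$ as a function on a dense Zariski open subset of $Y$. Its energy and its squared norm are then fixed multiples of those of $u$. By the observation after Lemma~\ref{lem:cutoff}, it follows that $\lambda_k(Y)\le C\lambda_k(Z)$. Now apply (1) to $Y$. \qed

\subsection{Optimality}\label{ss:optimal}
Let $f_0=l_1\cdots l_d$ define $d$ general lines in the plane, and work in an affine chart containing all the nodes. By the Morse lemma with parameters, a polynomial $f$ near $f_0$ takes the form $xy-t_{ab}(f)$ near the node $l_a=l_b=0$. The function $t_{ab}$ is holomorphic, and its differential at $f_0$ is, up to sign, evaluation at the node. The polynomials $f_0/(l_al_b)$ show that these differentials are independent.

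There is thus a family $f_t\to f_0$ with $t_{a,a+1}(f_t)=t$ for $1\le a<d$, and with all other $t_{ab}(f_t)=0$. A polynomial near $f_0$ can be reducible only if some $t_{a,a+1}$ vanishes, since otherwise the curve is reduced and its regular part is connected. Hence $\delta_1(f_t)$ is comparable to $|t|$.

Let $u$ be equal to $a$ on the part of the curve near the $a$-th line, and affine in $\log|x|$ on each of the $d-1$ necks $xy=t$. Its energy is $(d-1)(2\pi+o(1))/\log(1/|t|)$. The squared norm of $u$ minus its mean tends to $d(d^2-1)/12$.

Regarding $f_t$ as a form in $n+2$ variables does not change $\delta_1$. General plane sections of the resulting cone $Z_t$ are projectively equivalent to the curve. By Lemma~\ref{lem:crofton}, the pullback of $u$ to $Z_t$ has the same distribution as $u$ and $n$ times its energy. Consequently,
\[
\limsup_{t\to0}\ \lambda_1(Z_t)\log\frac1{\delta_1(f_t)}\le\frac{24\pi n}{d(d+1)}.
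\]

\section{Test functions}\label{sec:test}

We now prove a converse to the results above, for equations whose discriminant is not too small.

\begin{prop}\label{prop:test}
Let $A\ge d$ and assume $\dist(Q,Z)\ge1/A$. Let $P$ be an equation of weight $m\le A$ for $(Q,B)$ whose discriminant $\Delta(z)$ vanishes on $B$ and satisfies $\|\Delta\|\ge e^{-A}$. For a suitable constant $C$, if $P$ has a $(k,\eps)$-factorization with $\eps>0$ and $\log(1/\eps)\ge A^C$, then
\[
\lambda_k(Z)\le\frac{A^C}{\log(1/\eps)}\qquad\text{and}\qquad\log\frac1{h_k(Z)}\ge\frac{\log(1/\eps)}{A^C}.
\]
\end{prop}

\subsection{Proof of Proposition~\ref{prop:test}}
Let $D=\Delta/\|\Delta\|$, a form of degree $\nu=md(d-1)\le A^3$, and let $T=\log(1/\eps)/(2d)$.

\smallskip
\emph{Step 1: separation of the sheets.}
Let $|z|=1$ and $|D(z)|>e^{-T}$. The roots of $P(z,\cdot)$ lie in the unit disc, and $|\Delta(z)|\ge e^{-T-A}$. So they are at mutual distances at least $2\gamma$, where $\gamma=\exp(-T-3A^2)$. On the circle of radius $\gamma$ around a root, we have
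\[
|P|\ge\gamma^d\ge\sqrt\eps\,\exp(-3A^3),\qquad|P-P_0\cdots P_k|\le\eps\,A^C2^d.
\]
By the assumption on $\eps$ and Rouch\'e's theorem, each circle encloses exactly one root of $P_0\cdots P_k$. That root belongs to a unique factor $P_a$.

In this way every point of the fiber receives an index $a$. The index is locally constant and does not depend on the choice of the unit vector $z$. Every index occurs in each fiber, since the $d$ circles enclose all roots of the product. Thus $p^{-1}\{|D|>e^{-T}\}\subset Z_\reg$ is a disjoint union of open sets $U_0,\dots,U_k$, each of which maps onto $\{|D|>e^{-T}\}$.

\smallskip
\emph{Step 2: volume of the transition region.}
Let $X=p^{-1}\{|D|\le e^{-T/2}\}$. We claim that
\begin{equation}\label{eq:transition}
\mu(X)\le A^C\exp\bigl(-T/(2d\nu)\bigr).
\end{equation}
The map $p$ may contract volume, so we average over nearby projections. Let $\beta=c/(A\nu)$ with $c$ small. For $\theta$ in the unit ball of $\mathrm{Hom}(\C^{N+1},\C^{n+1})$, set $\xi_\theta=\xi+\beta\theta$. By~\eqref{eq:xi}, it defines a finite map $p_\theta\colon Z\to\PP^n$. Let
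\[
D_\theta(z)=\prod_{\xi_\theta(x)=z}D(\xi(x)),
\]
with $x$ in the cone over $Z$, counted with multiplicity. This is a form of degree $d\nu$.

If $|z|=1$ and $\xi_\theta(x)=z$, then $|\xi(x)-z|\le2c/\nu$. So all factors have modulus at most $2$, and those with $[x]\in X$ have modulus at most $2e^{-T/2}$. If moreover $|D(z)|=1$, then all factors have modulus at least $1/2$, by~\eqref{eq:cauchy}. It follows that $|D_\theta|\le4^de^{-T/2}\|D_\theta\|$ on $p_\theta(X)$. By~\eqref{eq:sublevel},
\begin{equation}\label{eq:ptheta}
\int_Xp_\theta^*\omega^n\le Cd\exp\bigl(-T/(2d\nu)\bigr).
\end{equation}

Let $x$ be a regular point of the cone over $Z$, with tangent space $\mathcal T\subset\C^{N+1}$. At $[x]$ we have
\begin{equation}\label{eq:jacobian}
p_\theta^*\omega^n=\bigl|\det(\xi_\theta|_{\mathcal T})\bigr|^2\,\bigl(|x|/|\xi_\theta(x)|\bigr)^{2n+2}\,\omega^n,
\end{equation}
and $|\xi_\theta(x)|\le2|x|$. The determinant is a polynomial in $\theta$ with top homogeneous part $\beta^{n+1}\det(\theta|_{\mathcal T})$. Homogeneous parts are orthogonal in $L^2$ of the ball. So the average of $p_\theta^*\omega^n$ over $\theta$ is at least $c\beta^{2n+2}\omega^n$. Averaging~\eqref{eq:ptheta} now gives~\eqref{eq:transition}.

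\smallskip
\emph{Step 3: conclusion.}
Let $u_a=\chi_T\one_{U_a}$. These are Lipschitz functions with disjoint compact supports in $Z_\reg$. The set $\{u_a=1\}$ maps onto $\{|D|\ge e^{-T/2}\}$, which has volume at least $1/2$ by~\eqref{eq:sublevel}. By~\eqref{eq:xi} and~\eqref{eq:jacobian} with $\theta=0$, we have $p^*\omega^n\le A^C\omega^n$. Hence $\mu\{u_a=1\}\ge A^{-C}$.

Lemma~\ref{lem:cutoff} gives $\En(u_a)\le A^C/T$, and the bound on $\lambda_k$ follows. Since $\nabla u_a$ vanishes outside $X$, the Cauchy--Schwarz inequality and~\eqref{eq:transition} give
\[
\int|\nabla u_a|\,d\mu\le A^C\exp\bigl(-T/(4d\nu)\bigr)\int u_a\,d\mu.
\]
After smoothing $u_a$, the coarea formula provides a regular superlevel set whose isoperimetric ratio is at most $A^C\exp(-T/(4d\nu))$. These $k+1$ sets are disjoint, which proves the bound on $h_k$. \qed

\subsection{Proof of Theorem~\ref{thm:families}}
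Here constants may depend on the family. By compactness, it is enough to work near a point $s_0\in K$.

\smallskip
(1) Among forms of a given degree, the products of $k+1$ forms of positive degree make up a Zariski closed cone defined over $\mathbb Q$. Let $R_1,\dots,R_q$ be homogeneous equations for it with integer coefficients. They are Lipschitz on bounded sets, so
\begin{equation}\label{eq:noether}
|R_i(F)|\le C\,\|F\|^{\deg R_i}\,\delta_k(F).
\end{equation}
Choose Chow forms $F_s$ depending holomorphically on $s$ near $s_0$. Their irreducible factors correspond to the components of $Z_s$. So the common zero set of the functions $R_i(F_s)$ is $S_k$. By \L ojasiewicz's inequality~\cite{BM88} and~\eqref{eq:noether}, there is $\alpha>0$ such that $\delta_k(F_s)\ge c\min\{1,\dist(s,S_k)\}^\alpha$ near $s_0$. We conclude by Theorem~\ref{thm:distance}(2).

\smallskip
(2) Choose $Q$ disjoint from $Z_{s_0}$, and a linear form $W$ that separates the points of a general fiber of $Z_{s_0}$. Scale $W$ so that $|W|\le1$ on all nearby cycles. Let $P_s$ be its characteristic polynomial on the cycle $Z_s$. In terms of the Chow form, evaluated on $n+1$ linear forms,
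\[
P_s(1,\zeta,w)=\frac{F_s(z_1-\zeta_1z_0,\dots,z_n-\zeta_nz_0,\,wz_0-W)}{F_s(z_1,\dots,z_n,z_0)}.
\]
So $P_s$ is holomorphic in $s$, and it is multiplicative under sums of cycles. As $Z_{s_0}$ is reduced, the discriminant of $P_s$ has norm bounded below near $s_0$. Its zero set is a branch hypersurface for $Z_s$.

If $s$ is within a small distance $\eps>0$ of a point $s'\in S_k$, then the factors of $P_{s'}$ give a $(k,C\eps)$-factorization of $P_s$. Proposition~\ref{prop:test}, with a fixed $A$, then yields $\lambda_k(Z_s)\le C/\log(1/\eps)$. If $\dist(s,S_k)$ is bounded below, we use~\eqref{eq:crude}. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:nodal}]
The components of $Z_s$ correspond to the connected components of the spanning subgraph of $G$ with edge set $\{e:t_e(s)\ne0\}$. Near $0$, the set $S_k$ is therefore the common zero set of the products $\prod_{e\in F}t_e$, where $F$ runs over the forests with $|V|-k$ edges.

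By \L ojasiewicz's inequality and the Lipschitz continuity of these products, $L_k(s)$ is comparable to $\min_F\sum_{e\in F}\ell_e$. By the greedy algorithm, this minimum is attained by the $|V|-k$ shortest edges of a minimal spanning tree. The longest of these is the $k$-th longest edge of the tree. Theorem~\ref{thm:families} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:height}]
Use~\eqref{eq:noether} with $k=1$ and $F=f$. Some $R_i(f)$ is a non-zero integer, so $\log(1/\delta_1(f))\le C(N,d)\log H$. Now apply Theorem~\ref{thm:distance}(1).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

When $Z$ is close to a non-reduced cycle, linear forms separate the sheets of $p$ poorly, and Proposition~\ref{prop:test} is of little use for them. We first construct an equation of higher weight that avoids this difficulty.

\begin{lem}\label{lem:separate}
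Let $B=\{b=0\}$ be a branch hypersurface for $Q$, and assume that $\dist(y,B)\ge r$ for some $y\in\PP^n$. Then there is an equation of weight $m\le d^C$ for $(Q,B)$ whose discriminant $\Delta$ vanishes on $B$ and satisfies $\|\Delta\|\ge\exp(-d^C)$.
\end{lem}

\begin{proof}
Use coordinates $z=(1,\zeta)$ centered at $y$, as in Section~\ref{sec:factor}. The manifold $Z^\circ=p^{-1}(\C^n\setminus B)$ is a finite unramified covering of a Stein domain in $\C^n$. We equip it with the pulled back Euclidean metric.

H\"ormander's estimate holds on $Z^\circ$, see~\cite[Theorem~4.4.2]{Hor90} and~\cite[Chapter~VIII, \S6]{Dem}. It states that, for every plurisubharmonic function $\varphi$ and every $\bar\partial$-closed $(0,1)$-form $\alpha$ with $\int|\alpha|^2e^{-\varphi}<\infty$, there is a solution of $\bar\partial v=\alpha$ with
\[
\int_{Z^\circ}|v|^2e^{-\varphi}(1+|\zeta|^2)^{-2}\le C\int_{Z^\circ}|\alpha|^2e^{-\varphi}.
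\]

Number the points of $p^{-1}(y)$ as $x_1,\dots,x_d$. Let $g_0$ be a smooth function supported above $|\zeta|\le r/2$, equal to $j$ on the sheet of $x_j$ above $|\zeta|\le r/4$, with $|g_0|\le d$ and $|\nabla g_0|\le Cd/r$. Apply the estimate with $\alpha=\bar\partial g_0$ and $\varphi=2n\log|\zeta|$. The right-hand side is at most $d^C$. The solution $v$ is holomorphic near $x_j$ and vanishes there, because $e^{-\varphi}$ is not integrable near $x_j$. So $g=g_0-v$ is holomorphic on $Z^\circ$, with
\[
g(x_j)=j,\qquad\int_{Z^\circ}|g|^2(1+|\zeta|^2)^{-n-2}\le d^C.
\]

Equivalently, the section $\sigma=z_0g$ of $p^*\mathcal O(1)$ satisfies $\int|\sigma|^2p^*\omega^n\le d^C$. Being square integrable, it extends holomorphically to $Z\setminus p^{-1}(B)$. Consider a point whose image is at distance $\tau$ from $B$. At this point, the mean value inequality on its sheet gives $|\sigma|\le d^C\tau^{-n}$, and~\eqref{eq:cauchy} gives $|b|\le Cd^2\tau$. Hence, for a suitable constant $C_1$, the section
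\[
W=d^{-C_1}b^{n+1}\sigma
\]
satisfies $|W|\le|b|\le1$. It defines an equation of weight $m=(n+1)d(d-1)+1$. All roots of this equation vanish on $B$, and so does $\Delta$.

It remains to bound $\Delta$ from below. For every unit vector $\theta$, the zeros of $t\mapsto b(1,t\theta)$ have modulus at least $r$. Hence $|b(1,t\theta)|\le|b(y)|(1+|t|/r)^{d(d-1)}$. Since $\|b\|=1$, this forces $|b(y)|\ge(r/2)^{d^2}$. The roots above $y$ are $d^{-C_1}b(y)^{n+1}j$ for $1\le j\le d$. Therefore $|\Delta(y)|\ge\exp(-d^C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $Z$ has a $(k,\rho)$-splitting. By Proposition~\ref{prop:factor}, the equation given by Lemma~\ref{lem:separate} has a $(k,\exp(d^C)\rho)$-factorization. Apply Proposition~\ref{prop:test} to it, with $A=d^C$. We obtain a constant $C_2$ such that
\begin{equation}\label{eq:final}
\lambda_k(Z)\le\frac{d^{C_2}}{\log(1/\rho)}\quad\text{and}\quad\log\frac1{h_k(Z)}\ge\frac{\log(1/\rho)}{d^{C_2}},\qquad\text{provided that }\log\frac1\rho\ge d^{C_2}.
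\end{equation}
Let $C_3$ be a sufficiently large constant.

We begin with the lower bound. It is clear if $\lambda_k\ge d^{-C_3}$. Otherwise, take $\lambda$ with $\lambda_k<\lambda<d^{-C_3}$. Theorem~\ref{thm:split}(1) gives a splitting with $\log(1/\rho)\ge d^{-C}/\lambda\ge d^{C_2}$. By~\eqref{eq:final}, we get $\log(1/h_k)\ge d^{-C}/\lambda$. Letting $\lambda\to\lambda_k$ proves the lower bound.

We turn to the upper bound. If $h_k\ge\exp(-d^{C_3})$, it follows from~\eqref{eq:crude}. Otherwise, take $h$ with $h_k<h<\exp(-d^{C_3})$. Theorem~\ref{thm:split}(2) gives a splitting with $\rho=30nd^2h\le\sqrt h$. By~\eqref{eq:final}, we get $\lambda_k\le d^C/\log(1/h)$. Letting $h\to h_k$ proves the upper bound.
\end{proof}

\end{document}
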